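\documentclass[11pt]{amsart}
\usepackage[margin=2.4cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\DC}{\mathcal{DC}}
\newcommand{\Asym}{\mathrm{AsymLog}}
\newcommand{\vep}{\varepsilon}
\newcommand{\tr}{\mathsf{t}}
\newcommand{\hT}{\widehat{T}}
\newcommand{\hrho}{\widehat{\rho}}

\title[Minimal self-joinings in area-preserving flows]{Minimal self-joinings and isomorphism rigidity in smooth area-preserving flows on higher genus surfaces}
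\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Kanigowski, Ku\l{}aga-Przymus and Ulcigrai proved that the mixing minimal components of typical area-preserving flows on surfaces are mixing of all orders. We determine all the joinings of these flows, in every genus. Each of them has minimal self-joinings of all orders, any two are either disjoint or isomorphic, and distinct time rescalings are disjoint. Moreover, every measurable isomorphism is affine in the direction transverse to the flow, and it preserves the group of periods divided by the area. The results are proved for special flows over almost every interval exchange transformation, under every roof with asymmetric logarithmic singularities.
\end{abstract}

\maketitle

\section{Introduction and main results}

This paper concerns the ergodic theory of smooth area-preserving flows on surfaces. The mixing flows in this class are often compared with horocycle flows, since nearby orbits separate slowly and mainly along the flow direction. For horocycle flows, Ratner \cite{Rat} used this behaviour to classify joinings. We obtain such a classification for typical mixing surface flows with non-degenerate fixed points.

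\subsection{Locally Hamiltonian flows}
A smooth closed $1$-form $\eta$ on a closed connected surface with an area form defines an area-preserving flow, called \emph{locally Hamiltonian}. We assume that its fixed points are non-degenerate. The surface then splits into periodic components and minimal components. The word \emph{typical} refers to the Lebesgue measure class on the periods of $\eta$ relative to the fixed points.

Let $\mathscr U_{\neg min}$ be the open set of flows with a saddle loop homologous to zero. It contains an open and dense subset $\mathscr U'_{\neg min}$ on which the return times to a transversal have asymmetric logarithmic singularities (see Section~\ref{sec:reduction}). A typical flow in $\mathscr U'_{\neg min}$ is mixing on each minimal component. This is due to Sinai and Khanin \cite{SK} for Arnold flows on the torus, and to Ulcigrai \cite{Ul} and Ravotti \cite{Rav} in general.

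\subsection{Multiple mixing and joinings}
The main theorem of Kanigowski, Ku\l{}aga-Przymus and Ulcigrai \cite{KKU}, which extends work of Fayad and Kanigowski \cite{FK} in genus one, is that these components are typically mixing of all orders. Kanigowski and Ravotti \cite{KR} later obtained this conclusion for all the flows treated in \cite{Ul,Rav}. A recent preprint \cite{OAI}, which we do not use, announces that mixing always implies mixing of all orders. The argument of \cite{KKU} gives more than multiple mixing, however: it shows that every ergodic joining other than the product has finite fibers. It does not say which such joinings exist.

A \emph{joining} of finitely many probability-preserving flows is a measure on the product space which is invariant under the diagonal flow and has the given marginals. Two flows are \emph{disjoint} if the product is their only joining. A flow $(\varphi_t)$ has \emph{minimal self-joinings of all orders} \cite{Ru,dJR} if in every ergodic joining of finitely many copies of it, the coordinates split into mutually independent groups, and the coordinates within a group differ by constant time shifts. Since these joinings always exist, no stronger restriction is possible. A mixing flow with this property is mixing of all orders, has no non-trivial proper factor, and commutes only with its own time-$t$ maps.

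The \emph{frequency module} of a minimal component is the group of periods of $\eta$ along closed curves inside the component, divided by the area of the component. Our main result is the following.

\begin{thm}\label{thm:main}
For every genus, there is a full measure set of flows in $\mathscr U'_{\neg min}$ whose restrictions to minimal components have the following properties.
\begin{enumerate}[(1)]
\item Each restriction $(\varphi_t)$ has minimal self-joinings of all orders.
\item The rescalings $(\varphi_{pt})$ and $(\varphi_{p't})$ are disjoint for all distinct $p,p'\in\R\setminus\{0\}$.
\item Any two restrictions, possibly of different flows on different surfaces, are either disjoint or isomorphic. If they are isomorphic, they have the same frequency module.
\end{enumerate}
\end{thm}

The closest earlier results are in genus one. Zhai \cite{Zh} proved (1) for special flows over almost every rotation under a roof with one asymmetric singularity, and raised the possibility that cancellations produce other joinings in higher genus. Kanigowski, Lema\'nczyk and Ulcigrai \cite{KLU} proved disjointness of rescalings for typical Arnold flows on the torus. Berk and Ulcigrai \cite{BU}, who treat rational rescalings of the non-mixing minimal flows, list (2) as an open problem in genus at least two. Part (3) answers, for this class, the question of Fr\k{a}czek, Kanigowski and Ulcigrai \cite{FKU} whether two locally Hamiltonian flows are disjoint unless they are arithmetically related. Related rigidity results for roofs of bounded variation over rotations are in \cite{FL,DK}.

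We deduce Theorem~\ref{thm:main} from results on special flows $T^f$ over interval exchange transformations (IETs) $T$, under roofs in the class $\Asym(T)$ of Definition~\ref{def:roof}. In Section~\ref{sec:DC} we define a set $\DC$ which contains almost every IET, for each irreducible combinatorial datum on any number of intervals.

\begin{thm}\label{thm:joinings}
Let $T_1,\dots,T_n\in\DC$ and $f_i\in\Asym(T_i)$. In every ergodic joining of $T_1^{f_1},\dots,T_n^{f_n}$, the coordinates split into mutually independent groups, and the coordinates within a group are images of one another under isomorphisms. An isomorphism between two of these flows is unique up to a time shift. In particular, each flow has minimal self-joinings of all orders. Moreover, its distinct rescalings are disjoint.
\end{thm}

\subsection{Rigidity of isomorphisms}
It remains to describe the isomorphisms. Write $\bar f=\int f$, let $C_f\neq0$ be the total asymmetry of the singularities of $f$, and let $\Lambda(T)\subset\R$ be the group generated by the translations $Tx-x$. If $E$ has positive measure, let $T_E$ be the first return map to $E$, and let $f_E$ be the sum of $f$ up to the first return.

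\begin{thm}\label{thm:iso}
Let $T,S\in\DC$, $f\in\Asym(T)$ and $g\in\Asym(S)$, and put $c=C_f\bar g/(C_g\bar f)$. If $\Psi$ is an isomorphism from $T^f$ to $S^g$, then
\[
|C_f|=|C_g|,\qquad \Lambda(T)/\bar f=\Lambda(S)/\bar g,
\]
and there is $b\in\R$ such that, for almost every $(x,t)$, the point $(y,s)=\Psi(x,t)$ satisfies
\[
y\in cx+b+\Lambda(S).
\]
Consequently, $T^f$ and $S^g$ are isomorphic if and only if there are a set $E$ of positive measure and an affine map $a$ of slope $c$ which conjugates $T_E$ to $S_{a(E)}$, such that $f_E-g_{a(E)}\circ a$ is a measurable coboundary for $T_E$.
\end{thm}

The full measure set does not depend on the roofs, and the theorem applies to every pair in it. Over a rotation the criterion takes a simpler form.

\begin{cor}\label{cor:rot}
Suppose that $T,S\in\DC$ are the same rotation of $\R/\Z$, with possibly different marked points, and let $f\in\Asym(T)$, $g\in\Asym(S)$. If $f-g(\cdot+b)$ is a measurable coboundary for some $b$, then $T^f$ and $S^g$ are isomorphic. Otherwise they are disjoint.
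\end{cor}

\begin{rem}
Some assumption on the base is needed. Over any rotation, a roof of period $1/2$ gives a flow with an extra symmetry, and there are even non-mixing flows with asymmetric singularities \cite{FKZ}. We do not decide whether, in higher genus, the set $E$ in Theorem~\ref{thm:iso} can be taken to be an interval.
\end{rem}

\subsection{Outline and structure of the paper}
Two orbits at transverse distance $\delta$ acquire a time lag of about $C_f\delta n\log n$ after $n$ returns. For almost every point, this estimate is valid at every scale in at least one direction of time; the idea of switching direction comes from \cite{FK,KKU}. We use it to show that the local branches of a joining with finite fibers are Lipschitz in the transverse direction, up to a logarithm.

For a self-joining, we put both base coordinates $x,y$ in one large Rokhlin tower of height about $Q$ and write $y=T^ux+\zeta$. Comparing $y$ with an iterate of $x$ along a near return is also the starting point of \cite{Zh}. The new step is to use \emph{two} independent near returns $(n_i,\delta_i)$ in the same tower. Along each one, the return times of $x$ and $y$ differ by about $C_f(\zeta n_i+u\delta_i)\log Q$, and the Lipschitz estimate forces this difference to be bounded. Hence $\zeta Q$ and $u/Q$ are both almost as small as $1/\log Q$. If $\zeta\ne0$, a much longer return then produces a lag due to $\zeta$ which $u$ is too small to compensate. Only the total asymmetry enters, so cancellations between singularities play no role. Our towers come from induced maps close to a rotation; a degeneration of this kind is used for another purpose in \cite{BU}.

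An isomorphism matches near returns of the two flows, and the numbers of steps correspond up to a power-saving error. A Diophantine property of the suspension heights makes this matching exactly additive and independent of the scale. This yields Theorem~\ref{thm:iso}.

\smallskip
\noindent\textbf{Structure of the paper.} Section~\ref{sec:background} collects background and the results we quote. Section~\ref{sec:DC} introduces the Diophantine conditions and shows that they have full measure. Section~\ref{sec:BS} contains the estimates on Birkhoff sums. Self-joinings are classified in Section~\ref{sec:MSJ} and isomorphisms in Section~\ref{sec:iso}. The remaining statements are deduced in Section~\ref{sec:conclusions}.

\section{Background material}\label{sec:background}

We write $U\ll V$ for $U=O(V)$, and $U\asymp V$ if $U\ll V\ll U$. Constants may depend on the IETs, the roofs and other objects fixed in advance, but not on points or scales. A \emph{dyadic} integer is a power of $2$.

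\subsection{Special flows over IETs}
Let $T=(\lambda,\pi)$ be an IET of $I=[0,1)$ with irreducible combinatorial datum $\pi$, exchanging $d$ intervals $I_\alpha=[l_\alpha,r_\alpha)$ of lengths $\lambda_\alpha$. On $I_\alpha$ it is the translation by $\omega_\alpha$, where $\omega=\Omega\lambda$ and $\Omega=\Omega_\pi$ is an antisymmetric integer matrix. Thus $\Lambda(T)=\sum_\alpha\Z\omega_\alpha$. The form induced by $\Omega$ on $\Z^d/(\Z^d\cap\ker\Omega)$ is the intersection form of a closed surface, so it is unimodular \cite{Yo}. We denote by $e(x)$ the distance from $x$ to the set of \emph{endpoints} $l_\alpha,r_\alpha$.

\begin{defn}\label{def:roof}
A function $f$ belongs to $\Asym(T)$ if it is bounded below by a positive constant, it is $C^2$ in the interior of each $I_\alpha$, the limits
\[
C_\alpha^+=\lim_{u\to0^+}u^2f''(l_\alpha+u),\qquad C_\alpha^-=\lim_{u\to0^+}u^2f''(r_\alpha-u)
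\]
exist in $[0,\infty)$, and $C_f:=\sum_\alpha(C^-_\alpha-C^+_\alpha)\neq0$.
\end{defn}

This is the class of \cite{KKU}. Integrating, we find $|f''|\ll e^{-2}$, $|f'|\ll e^{-1}$ and $f\ll 1+|\log e|$, and also
\begin{equation}\label{eq:intf}
\int_{\{e>u\}}f'=(C_f+o(1))\log(1/u)\qquad(u\to0).
\end{equation}
Birkhoff sums are denoted by
\[
f_n=\sum_{0\le j<n}f\circ T^j\quad(n\ge0),\qquad f_n=-\sum_{n\le j<0}f\circ T^j\quad(n<0).
\]
The special flow $T^f$ acts on $X_f=\{(x,s):0\le s<f(x)\}$ with normalized area. Its time-$t$ map sends $(x,s)$ to $(T^nx,s+t-f_n(x))$, where $n$ is chosen so that this point lies in $X_f$. For $p>0$, the rescaling of $T^f$ by $p$ is isomorphic to $T^{f/p}$. The inverse flow is isomorphic to the special flow over $T^{-1}$ under $f\circ T^{-1}$, a roof with the same integral and the same asymmetry as $f$.

\subsection{Locally Hamiltonian flows as special flows}\label{sec:reduction}
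We use the reduction in \cite{Rav} and \cite[Section 2.3]{KKU}. Each minimal component of a flow in $\mathscr U'_{\neg min}$ is isomorphic to a special flow $T^f$ with $f\in\Asym(T)$. Before normalization, the lengths $\lambda_\alpha$ are among the period coordinates of $\eta$. Hence a property of almost every IET holds for all minimal components of a typical flow. In the transverse coordinate given by $\eta$, the translations of $T$ generate the periods of the component, and $\int f$ is its area. So the frequency module is $\Lambda(T)/\bar f$, which is unaffected by normalizing the length of $I$.

\subsection{Finite extension joinings}
The next statement combines the mixing theorem of \cite{Ul,Rav}, the switchable Ratner property proved in \cite[Theorem 1.4]{KKU}, and its consequence for joinings proved in \cite{FK}.

\begin{thm}\label{thm:FEJ}
For almost every IET $T$ and every $f\in\Asym(T)$, the flow $T^f$ is mixing. Every ergodic joining of $T^f$ with an ergodic flow on a space $Y$ is either the product, or has finitely supported conditional measures over almost every point of $Y$.
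\end{thm}

\subsection{Rauzy--Veech induction}\label{sec:RV}
We refer to \cite{Yo} for the algorithm. Given induction times $n_0<n_1<\cdots$, let $I^{(\ell)}$ be the inducing interval at time $n_\ell$. The induced IET exchanges intervals $I^{(\ell)}_\alpha$ with lengths $\lambda^{(\ell)}_\alpha$, translations $\omega_\alpha^{(\ell)}$ and return times $h^{(\ell)}_\alpha$. Put $q_\ell=\max_\alpha h_\alpha^{(\ell)}$. The intervals $T^jI_\alpha^{(\ell)}$, $0\le j<h_\alpha^{(\ell)}$, are the \emph{floors} of the tower $\alpha$ of level $\ell$. The floors of all these towers form a partition $\cP_\ell$ of $I$, and each floor is contained in an interval exchanged by $T$.

There are non-negative matrices $B_\ell,A_\ell\in SL(d,\Z)$, with $B_{\ell+1}=B_\ell A_\ell$, such that
\[
\lambda=B_\ell\lambda^{(\ell)},\qquad \omega^{(\ell)}=B_\ell^\tr\omega,\qquad h^{(\ell)}=B_\ell^\tr(1,\dots,1)^\tr .
\]
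Put $A_{k,\ell}=A_k\cdots A_{\ell-1}$. Its $(\alpha,\beta)$ entry counts the floors of the tower $\beta$ of level $\ell$ inside a given floor of the tower $\alpha$ of level $k$. The norm of a matrix is its largest column sum. The times are \emph{balanced} if $h_\alpha^{(\ell)}\asymp q_\ell$ and $\lambda_\alpha^{(\ell)}\asymp1/q_\ell$, and \emph{positive} if all entries of every $A_\ell$ are positive. For such times,
\begin{equation}\label{eq:basic}
h_\alpha^{(\ell+1)}\ge q_\ell,\qquad 2^{\ell-k}\ll\|A_{k,\ell}\|\asymp q_\ell/q_k,
\end{equation}
and $I^{(\ell+1)}$ is contained in the leftmost interval $I^{(\ell)}_\alpha$.

\begin{prop}[{\cite[Proposition 5.1]{KKU}}]\label{prop:forback}
Let $T$ satisfy the Keane condition, and let the times be positive and balanced. There are $L\ge1$ and $c_0>0$ such that, for every $x\in(0,1)$ and all sufficiently large $\ell$, at least one of the segments $\{T^jx:0\le j<q_\ell\}$ and $\{T^jx:-q_\ell\le j<0\}$ stays at distance more than $c_0/q_{\ell+L}$ from the endpoints.
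\end{prop}

\section{Diophantine conditions for IETs}\label{sec:DC}

\subsection{The conditions}
We first describe the towers used for self-joinings.

\begin{defn}\label{def:towers}
An IET $T$ has \emph{doubly periodic towers} if, for every integer $k\ge1$ and every $\vep>0$, there is $\theta>0$ such that the following holds for arbitrarily large integers $Q$. There are an interval $J$, an integer $H\in[Q/2,Q]$, integers $1\le n_1,n_2\le Q$, and reals $\delta_1,\delta_2$ with
\[
|\delta_i|\le2/Q,\qquad |n_1\delta_2-n_2\delta_1|\ge1/2,
\]
such that, writing $J_i$ for the convex hull of $J\cup(J+k\delta_i)$:
\begin{enumerate}[(a)]
\item the sets $T^aJ$, $0\le a<H$, are disjoint and have total measure greater than $1-\vep$;
\item for $i=1,2$ and $0\le a<\max(H,n_i)$, the set $T^aJ_i$ is an interval at distance at least $\theta/Q$ from the endpoints, and $T^{n_i}x=x+\delta_i$ on $J_i$;
\item every orbit segment of length $Q$ visits each interval of length $1/Q$ at most $1/\theta$ times.
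\end{enumerate}
\end{defn}

Let $\Lambda_\ell(R)$ be the set of numbers $\sum_\alpha v_\alpha\omega_\alpha^{(\ell)}$ with $v_\alpha\in\Z$ and $|v_\alpha|\le R$.

\begin{defn}\label{def:DC}
We write $T\in\DC$ if both $T$ and $T^{-1}$ satisfy the conclusions of Theorem~\ref{thm:FEJ} and, for some sequence of induction times, the following conditions.
\begin{enumerate}[(D1)]
\item The times are positive and balanced. The images of the positive cone under the $A_\ell$ have uniformly bounded diameter in the Hilbert metric. We have $\|A_\ell\|\le\ell^{O(1)}$ for large $\ell$, and $\ell^{-1}\log q_\ell$ has a positive finite limit. For some $b_0$, the set $\cL=\{\ell:\|A_{\ell-1}\|\le b_0\}$ has positive density.
\item For every $L\ge 1$ there is $\gamma\in(0,1/4)$ such that $\sum\ell^{-1+2\gamma}<\infty$, where the sum is over those $\ell$ with $q_{\ell+L}>\ell^{1/2}q_{\ell-1}$.
\item $T$ has doubly periodic towers.
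\item Any $d-1$ of the lengths are algebraically independent over $\Q$, and $|T^mx-x|\gg|m|^{-d-1}$ for all $x$ and all $m\ne0$.
\item There is a homomorphism $\chi_T\colon\Lambda(T)\to\R$ with $\sum_\alpha\lambda_\alpha\chi_T(\omega_\alpha)=1$ such that, for large $\ell$, all $R\ge1$ and all non-zero $D\in\Lambda_\ell(R)$,
\[
|\chi_T(D)|\gg q_\ell\,\ell^{-2}R^{-d-1}.
\]
\item If $\vartheta\in\R^d$ and $|B_\ell^\tr\vartheta|\le q_\ell^{-1+o(1)}$ along a subsequence, then $\vartheta\in\R\omega$.
\end{enumerate}
\end{defn}

Condition (D4) implies that the lengths are rationally independent, so the Keane condition holds. Conditions (D5) and (D6) are needed only in Section~\ref{sec:iso}.

\subsection{Full measure of the conditions}

\begin{prop}\label{prop:full}
Almost every IET belongs to $\DC$.
\end{prop}

\begin{proof}
Inversion preserves the measure class, so it is enough to consider $T$.

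\emph{Conditions (D1) and (D2).} We use the exponential tails theorem of Avila, Gou\"ezel and Yoccoz \cite[Theorem 4.10]{AGY}, in the form given in \cite[Sections 2.6 and 3.1]{KKU}. The domain of the natural extension of Rauzy--Veech induction contains a precompact set $\widehat Y$, of finite positive measure, such that the matrix $A$ of the first return to $\widehat Y$ satisfies $\int\|A\|^{1/2}<\infty$. The returns are balanced. For some fixed $\bar\ell$, products of $\bar\ell$ consecutive matrices are positive with uniformly bounded Hilbert diameter.

Almost every lift of almost every IET enters $\widehat Y$, and we keep every $\bar\ell$-th visit. On $\widehat Y$ the resulting sequence $(A_\ell)$ is stationary. By H\"older's inequality, $\|A_0\|^a$ is integrable for $a=1/(2\bar\ell)$. The Borel--Cantelli lemma and the ergodic theorems of Birkhoff and Kingman give (D1).

If $q_{\ell+L}>\ell^{1/2}q_{\ell-1}$, then one of the $L+1$ matrices $A_{\ell-1},\dots,A_{\ell+L-1}$ has norm greater than $\ell^{1/(2L+2)}$. This has probability $O(\ell^{-a/(2L+2)})$. So the sum in (D2) has finite expectation when $2\gamma<a/(2L+2)$.

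\emph{Condition (D3).} Every Rauzy class contains a standard datum \cite{Rau}: a letter $\mathsf A$ is first before the exchange and last after it, and a letter $\mathsf B$ is last before and first after. Fix an induction path with positive matrix which ends at this datum. At the end of this path, the ratios of return times are bounded by a constant $\nu$ which depends only on the path.

Given $k$ and $\vep<1/2$, choose a large integer $P$ and then a small $\vep'>0$. The induction is conservative and ergodic \cite{Ve82}. So almost every orbit infinitely often follows our path and arrives at an induced IET whose lengths, with $b=\lambda_{\mathsf B}$, satisfy
\[
|\lambda_{\mathsf A}-Pb|<\vep'b,\qquad \frac{\vep'b}{2d}<\lambda_\alpha<\frac{\vep'b}{d}\quad(\alpha\ne\mathsf A,\mathsf B).
\]
In this paragraph and the next, lengths, intervals and return times $h_\alpha$ refer to such an induced IET. Let $\mu<\vep'b$ be the total length of the other letters. The induced map translates $I_{\mathsf A}$ by $b+\mu$ and $I_{\mathsf B}$ by $-\lambda_{\mathsf A}-\mu$. Set
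\begin{gather*}
J=[\vep b/4,(1-\vep/4)b],\qquad H=(P-k-1)h_{\mathsf A},\qquad Q=n_1=Ph_{\mathsf A}+h_{\mathsf B},\qquad n_2=h_{\mathsf A},\\
\delta_2=b+\mu,\qquad \delta_1=P\delta_2-\lambda_{\mathsf A}-\mu=O(P\vep'b).
\end{gather*}

Since $\sum\lambda_\alpha h_\alpha=1$, we have $Qb=1+O(\vep')$. This gives the bounds on $\delta_i$ and on $n_1\delta_2-n_2\delta_1$. The intervals $J+j\delta_2$ are disjoint and $H/Q\ge(P-k-1)/(P+\nu)$, which gives (a). If $\vep'$ is small enough, then:
\begin{itemize}
\item $J_2+j\delta_2\subset I_{\mathsf A}$ for $0\le j\le P-k-1$;
\item $J_1+j\delta_2\subset I_{\mathsf A}$ for $0\le j<P$, and $J_1+P\delta_2\subset I_{\mathsf B}$;
\end{itemize}
and all these inclusions hold with a margin of at least $\vep b/8$. This gives (b). With $P$ and $\vep'$ fixed, all floors have length $\asymp1/Q$ and all towers have height $\asymp Q$, which gives (c). It suffices to treat countably many pairs $(k,\vep)$.

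\emph{Condition (D4).} Algebraic independence holds almost everywhere. By Borel--Cantelli, almost every $\lambda$ satisfies $|\langle v,\lambda\rangle|\gg|v|^{-d-1}$ for all non-zero $v\in\Z^d$. The number $T^mx-x$ is of the form $\langle v,\lambda\rangle$ with $|v|\ll|m|$, and it is non-zero because $T$ has no periodic points.

\emph{Condition (D5).} A lift of $T$ to the natural extension is a suspension datum $\tau$, with heights $\mathsf h=-\Omega\tau$ normalized by $\langle\lambda,\mathsf h\rangle=1$. By rational independence, $\langle v,\omega\rangle=0$ for an integer vector $v$ only if $\Omega v=0$, and then $\langle v,\mathsf h\rangle=0$. So $\chi_T(\omega_\alpha)=\mathsf h_\alpha$ defines a homomorphism. The normalized heights at time $n_\ell$ are the numbers $|I^{(\ell)}|\chi_T(\omega_\alpha^{(\ell)})$.

The invariant measure of a subset of $\widehat Y$ is proportional to the Lebesgue measure of the cone $\{(\lambda,t\tau):0<t\le1\}$ over it \cite{Ve82}, and these cones are uniformly bounded. If $v\in\Z^d$ and $\Omega v\neq0$, then $\tau\mapsto\langle v,\Omega\tau\rangle$ is a linear form of norm at least $1$. Hence the event $|\langle v,\mathsf h\rangle|<u$ has measure $O(u)$ in $\widehat Y$, uniformly in $v$. Apply this at time $n_\ell$ with $u=\ell^{-2}|v|^{-d-1}$, and sum over $v$ and $\ell$. If $\langle v,\omega^{(\ell)}\rangle\ne0$, then $v$ is not in the kernel of the matrix $\Omega$ at that time. Since $|I^{(\ell)}|\asymp1/q_\ell$, Borel--Cantelli gives (D5).

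\emph{Condition (D6).} The Lyapunov spectrum of the cocycle $B^\tr$ is symmetric and its top exponent is simple \cite{Ve86,Zo}. The top exponent is the growth rate of $q_\ell$. By Oseledets' theorem, the vectors in (D6) lie in the line corresponding to the lowest exponent. This line contains $\omega$, because $|\omega^{(\ell)}|\ll1/q_\ell$.
\end{proof}

\section{Birkhoff sums of roof functions with logarithmic singularities}\label{sec:BS}

In this section $T\in\DC$ and $f\in\Asym(T)$. We fix $L$ as in Proposition~\ref{prop:forback} and $\gamma$ as in (D2). The estimates are variants of those in \cite{Ul,Rav,KKU}, and we prove them in the form we need. Put
\[
\Theta_N=\exp\big((\log\log N)^2\big).
\]

\subsection{Equidistribution}

\begin{lemma}\label{lem:equi}
There is $\kappa>0$ such that, uniformly in $x$, in $0\le n\le N$ and in the interval $J$,
\[
\#\{0\le j<n:T^jx\in J\}-n|J|=\begin{cases}O(N^{1-\kappa})&\text{always},\\ o(N|J|)&\text{if }|J|\ge\Theta_N/N.\end{cases}
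\]
\end{lemma}

\begin{proof}
Let $k<\ell$. By (D1) and the contraction of the Hilbert metric, each column of $A_{k,\ell}$ is within projective distance $O(\varrho^{\ell-k})$ of $\lambda^{(k)}$, for some $\varrho<1$. We also have $\sum_\alpha h^{(k)}_\alpha(A_{k,\ell})_{\alpha\beta}=h_\beta^{(\ell)}$ and $\sum_\alpha h_\alpha^{(k)}\lambda_\alpha^{(k)}=1$. Hence a complete passage through the tower $\beta$ of level $\ell$ visits any $F\in\cP_k$ exactly $h_\beta^{(\ell)}|F|(1+O(\varrho^{\ell-k}))$ times.

Approximate $J$ from inside and outside by unions of floors of $\cP_k$. Split the orbit into complete passages of level $\ell$ and at most two incomplete ones. The discrepancy is then
\begin{equation}\label{eq:disc}
\ll(n+q_\ell)\big(q_k^{-1}+\varrho^{\ell-k}|J|\big)+q_\ell|J|.
\end{equation}

Let $\ell_0$ be maximal with $q_{\ell_0}\le N$, so that $\ell_0\asymp\log N$. Taking $k$ and $\ell$ near $\ell_0/3$ and $2\ell_0/3$ gives the first bound. For the second, let $k_0$ be minimal with $q_{k_0}\ge1/|J|$. Up to level $\ell_0+1$, consecutive ratios of the $q_\ell$ are at most $(\log N)^{O(1)}$. So $N|J|\ge\Theta_N$ implies $\ell_0-k_0\gg\log\log N$. Choose $k,\ell$ dividing $[k_0,\ell_0]$ into three nearly equal parts, and use \eqref{eq:basic} in \eqref{eq:disc}.
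\end{proof}

The function $f\mathbf 1_{\{e\ge N^{-2}\}}$ has variation $O(\log N)$. Decreasing $\kappa$, we deduce from Koksma's inequality that, for $|n|\le N$,
\begin{equation}\label{eq:time}
f_n(x)=n\bar f+O(N^{1-\kappa})\quad\text{if }\min_{|j|\le N}e(T^jx)\ge N^{-2}.
\end{equation}
Similarly, if $\xi\colon\Lambda(T)\to\R$ is a homomorphism, then $\xi(T^nx-x)$ is a Birkhoff sum of the step function $\xi(Tx-x)$. Hence, for $|n|\le N$,
\begin{equation}\label{eq:hom}
\xi(T^nx-x)=n\langle\xi\rangle_T+O(N^{1-\kappa}),\qquad\text{where }\langle\xi\rangle_T=\sum_\alpha\lambda_\alpha\xi(\omega_\alpha).
\end{equation}

\subsection{Growth of Birkhoff sums of derivatives}
For $|n|\le N$, let $R_N(x,n)$ be the sum of $1/e(T^jx)$ over those indices $j$ in the Birkhoff sum $f_n(x)$ for which $e(T^jx)\le\Theta_N/N$.

\begin{lemma}\label{lem:der}
Uniformly in $x$ and $|n|\le N$,
\[
f'_n(x)=C_fn\log N+o(N\log N)+O(R_N(x,n)),\qquad |(1/e)_n(x)|\ll N\log N+R_N(x,n).
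\]
\end{lemma}

\begin{proof}
Let $u_0=\Theta_N/N$. The terms with $e\le u_0$ contribute $O(R_N(x,n))$. Consider one half of an interval $I_\alpha$. For $u\ge u_0$, Lemma~\ref{lem:equi} shows that the number of orbit points in this half within distance $u$ of the adjacent endpoint is $|n|u+o(Nu)$. Integrate by parts, using $|f'|\ll e^{-1}$ and $|f''|\ll e^{-2}$. The terms with $e>u_0$ then sum to $n\int_{\{e>u_0\}}f'+o(N\log N)$. Now apply \eqref{eq:intf} and $\log(1/u_0)\sim\log N$. The same argument applies to $1/e$.
\end{proof}

If an orbit segment stays at distance at least $u$ from the endpoints and visits each interval of length $u$ at most $O(1)$ times, then comparison with the harmonic series gives
\begin{equation}\label{eq:harmonic}
R_N(x,n)\ll u^{-1}\log\Big(2+\frac{\Theta_N}{Nu}\Big).
\end{equation}

\begin{cor}\label{cor:tower}
Fix $k$ and $\theta$, and let $Q\to\infty$ through integers satisfying Definition~\ref{def:towers}(c). If $|n|\le kQ$ and the points in the sum $f'_n(x)$ stay at distance at least $\theta/Q$ from the endpoints, then
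\[
f'_n(x)=(C_f+o(1))\,n\log Q+O\big(Q(\log\log Q)^2\big).
\]
\end{cor}

\begin{proof}
Apply Lemma~\ref{lem:der} with $N=\max(|n|,\lceil Q/\log Q\rceil)$, and \eqref{eq:harmonic} with $u=\theta/Q$.
\end{proof}

\subsection{Backward or forward shearing}
Call $x$ \emph{forward $N$-regular} if $R_N(x,N)\le N(\log N)^{1-\gamma}$, and \emph{backward $N$-regular} if the same bound holds for $R_N(x,-N)$.

\begin{lemma}\label{lem:shear}
Suppose that $|n|\le N$, that $x$ is $N$-regular in the direction of $n$, and that $|\delta|N\log N\le(\log N)^{\gamma/2}$. If $N$ is large, then $T^n(x+\delta)=T^nx+\delta$ and
\[
f_n(x+\delta)-f_n(x)=C_f\,\delta\, n\log N+o(|\delta|N\log N).
\]
\end{lemma}

\begin{proof}
Every point $T^jx$ in the sum satisfies $|\delta|/e(T^jx)\le(\log N)^{-\gamma/2}$. So no endpoint separates the two orbits. By Taylor's formula, the difference of the sums is $\delta f'_n(x)+o(|\delta(1/e)_n(x)|)$. Apply Lemma~\ref{lem:der}.
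\end{proof}

\begin{lemma}\label{lem:typical}
\begin{enumerate}[(a)]
\item Outside a set of measure $O((\log N)^{-1+\gamma}(\log\log N)^2)$, points are $N$-regular in both directions.
\end{enumerate}
Moreover, almost every $x$ has the following properties.
\begin{enumerate}[(a)]\setcounter{enumi}{1}
\item For all large dyadic $N$, it is $N$-regular in at least one direction.
\item For all large $N$, we have $\sum_{|j|\le N}1/e(T^jx)\le N(\log N)^3$.
\item For all large $\ell$, its distance from the boundary of its floor in $\cP_\ell$ exceeds $\ell^{-2}/q_\ell$.
\end{enumerate}
\end{lemma}

\begin{proof}
Outside a set of measure $O(1/\log N)$, we have $e(T^jx)\ge1/(N\log N)$ for all $|j|\le N$. On the remaining set, the integral of $R_N(x,\pm N)$ is $O(N\log(\Theta_N\log N))=O(N(\log\log N)^2)$. Markov's inequality gives (a).

The same argument with truncation at $N^{-2}$ shows that the sum in (c) exceeds $N(\log N)^3/10$ with probability $O((\log N)^{-2})$. This is summable over dyadic $N$, and (c) follows. The exceptional set in (d) has measure $O(\ell^{-2})$, which is summable as well.

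For (b), let $q_{\ell-1}<N\le q_\ell$, so that $\ell\asymp\log N$. Suppose first that $q_{\ell+L}\le\ell^{1/2}q_{\ell-1}$. By Proposition~\ref{prop:forback}, in one direction the orbit of length $N$ stays at distance $u=c_0/q_{\ell+L}\gg1/(N\ell^{1/2})$ from the endpoints. By \eqref{eq:basic}, it visits each floor of $\cP_{\ell+L}$ at most once, and these floors have length $\asymp u$. So \eqref{eq:harmonic} bounds $R_N$ in that direction by $O(N(\log N)^{1/2}(\log\log N)^2)$, which proves regularity.

Each remaining value of $\ell$ corresponds to $O(\log\ell)$ dyadic values of $N$. By (a), their exceptional sets have total measure $O(\ell^{-1+\gamma}(\log\ell)^3)$. By (D2), this is summable over the remaining $\ell$.
\end{proof}

\section{Proof of the minimal self-joinings property}\label{sec:MSJ}

\subsection{Joinings on a cross section}\label{sec:section}
Let $T,S\in\DC$, $f\in\Asym(T)$ and $g\in\Asym(S)$, and write $\varphi=T^f$, $\psi=S^g$. We use the same $\gamma$ and $\kappa$ for both flows. Fix an ergodic joining $\rho$ of $\varphi$ and $\psi$ other than the product.

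The flow $\varphi\times\psi$ is the special flow under $f$ over the map
\[
\hT(x,p)=(Tx,\psi_{f(x)}p),\qquad (x,p)\in I\times X_g,
\]
through the identification $((x,p),t)\mapsto((x,t),\psi_tp)$. So $\rho$ corresponds to an ergodic $\hT$-invariant probability measure $\hrho$ which projects to Lebesgue measure on $I$. By Theorem~\ref{thm:FEJ}, its conditional measures over $x$ are finitely supported. We write $z=(x,y,s)$, where $p=(y,s)$, and we define $m=m(n,z)$ by
\[
\hT^nz=\big(T^nx,\ S^my,\ s+f_n(x)-g_m(y)\big).
\]
By the ergodic theorem, $m(n,z)/n\to\bar f/\bar g$ almost surely as $n\to\pm\infty$.

The distribution of $y$ under $\hrho$ is absolutely continuous. Indeed, the base coordinate of $\psi_tp$ equals $y$ for small $t\ge0$, so a null set charged by $y$ would be charged by the second marginal of $\rho$. By Fubini's theorem, after replacing $\rho$ by its image under $\mathrm{Id}\times\psi_t$ for a suitable $t$, we may assume that $s>0$ almost surely. This replacement affects none of our conclusions.

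We can now choose $r>0$ and a compact set $K$, of measure greater than $0.9$ and as close to $1$ as we wish, with two properties. First, on $K$ the point $y$ is not an endpoint of $S$, and $3r\le s\le g(y)-3r$. Second, distinct points of $K$ with the same $x$ are at distance more than $3r$, in the maximum metric. By compactness,
\begin{equation}\label{eq:K}
z,z'\in K,\quad |x-x'|+|y-y'|\to0,\quad |s-s'|\le2r\qquad\Longrightarrow\qquad s-s'\to0 .
\end{equation}

Call a compact set $W\subset K$ \emph{uniform} if:
\begin{itemize}
\item the projection $z\mapsto x$ is injective on $W$, so that $z$ is a continuous function of $x$ there;
\item the forward and backward frequencies of visits to $K$ converge to $\hrho(K)$ uniformly on $W$, and $m(n,z)/n$ converges uniformly on $W$;
\item $x$ and $y$ satisfy Lemma~\ref{lem:typical}(b)--(d), for $T$ and $S$ respectively, with thresholds independent of $z\in W$.
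\end{itemize}
By Egorov's theorem, uniform sets of positive measure exist; injectivity holds on any subset of $K$ of small diameter. If $\hrho$ is carried by a graph over $x$, there are uniform sets of measure arbitrarily close to $1$.

\subsection{Comparison of transverse distances}

\begin{prop}\label{prop:lip}
Let $W$ be uniform, let $z,z'\in W$ be distinct, and put $\delta=x'-x$, $\delta'=y'-y$.
\begin{enumerate}[(i)]
\item If $|\delta|$ is small enough, then $|\delta'|\le|\delta|\log^3(1/|\delta|)$.
\item Suppose that $x$ and $y$ are forward $N$-regular for all dyadic $N$ between $|\delta|^{-1}\log^{-5}(1/|\delta|)$ and $|\delta|^{-1}$. Then $\delta'/\delta\to c=C_f\bar g/(C_g\bar f)$ as $\delta\to0$.
\end{enumerate}
\end{prop}

\begin{proof}
As $\delta\to0$, continuity gives $\delta'\to0$ and $s'-s\to0$. Let $m=m(n,z)$. Suppose that $\hT^nz$ and $\hT^nz'$ lie in $K$, that $T^nx'=T^nx+\delta$, and that $S^my'=S^my+\delta'$. Put
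\[
\sigma=[f_n(x')-f_n(x)]-[g_m(y')-g_m(y)].
\]
We claim that
\begin{equation}\label{eq:dich}
|\sigma|\le3r/2\quad\Longrightarrow\quad\sigma=o(1).
\end{equation}
Indeed, let $s_n$ be the last coordinate of $\hT^nz$. Then the $X_g$-coordinate of $\hT^nz'$ is $\psi_{s_n+\sigma+s'-s}(S^my',0)$. By the choice of $K$ and the continuity of $g$, this time lies in $(0,g(S^my'))$. So it is the last coordinate of $\hT^nz'$, and \eqref{eq:K} applies.

By uniformity, for large $N$, every window of times $[N/2,N]$ or $[-N,-N/2]$ contains an $n$ for which both iterates lie in $K$.

(i) Suppose that the inequality fails for arbitrarily small $\delta$. Choose a dyadic $N$ with $|C_g\delta'|N\log N\in[r/3,r]$, and a direction in which $y$ is $N$-regular. In that direction, choose $n$ with both iterates in $K$, with $|n|\asymp N$ and with $N/3\le|m|\le N$. By Lemma~\ref{lem:shear}, $S^my'=S^my+\delta'$ and
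\[
r/10\le|g_m(y')-g_m(y)|\le r+o(1).
\]
Since $N\le1/|\delta|$, Lemma~\ref{lem:typical}(c) gives
\[
\sum_{|j|\le|n|}\frac{|\delta|}{e(T^jx)}\ll|\delta|N(\log N)^3\le|\delta'|N=o(1).
\]
Hence $T^nx'=T^nx+\delta$ and $f_n(x')-f_n(x)=o(1)$. This contradicts \eqref{eq:dich}.

(ii) Let $\Delta=\max(|\delta|,|\delta'|)$, and choose a dyadic $N$ with $(|C_f|+|C_g|)\Delta N\log N\in[r/3,r]$. By (i), $N$ lies in the stated range. Choose $n\asymp N$ with both iterates in $K$ and $0<n,m\le N$. Lemma~\ref{lem:shear}, applied to both flows, gives $|\sigma|\le r+o(1)$ and
\[
\sigma=\big(C_f\delta-C_g\delta'\bar f/\bar g\big)\,n\log N+o(1).
\]
By \eqref{eq:dich}, $\delta'=c\delta+o(\Delta)$, which proves (ii).
\end{proof}

\subsection{Self-joinings of order two}
In this subsection $S=T$ and $g=f$. The next lemma says that when both coordinates nearly return, a moderate difference between their return times must in fact be bounded.

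\begin{lemma}\label{lem:closing}
Let $W$ be uniform and let $A>0$. If $Q$ is large enough, $z\in W$, $\hT^nz\in W$ and
\[
|T^nx-x|\le A/Q,\qquad|T^ny-y|\le A/Q,\qquad|f_n(x)-f_n(y)|\le A\log Q,
\]
then $|f_n(x)-f_n(y)|\le\max_Ws$.
\end{lemma}

\begin{proof}
Let $\hT^nz=(x',y',s')$ and $\sigma=f_n(x)-f_n(y)$. Then $(y',s')=\varphi_{s+\sigma}(T^ny,0)$. Since $f$ is bounded below, $y'=T^j(T^ny)$ with $|j|\ll\log Q$. By Proposition~\ref{prop:lip}(i),
\[
|y'-T^ny|\le|y'-y|+A/Q\le Q^{-1/2}.
\]
Condition (D4) forces $j=0$. Hence $\sigma=s'-s$.
\end{proof}

\begin{prop}\label{prop:MSJ}
If $T\in\DC$ and $f\in\Asym(T)$, every ergodic self-joining of $\varphi=T^f$ is either the product or the graph of some $\varphi_t$.
\end{prop}

\begin{proof}
Let $\rho$ be ergodic and not the product. Suppose that, with positive probability, $y$ is in the $T$-orbit of $x$. Then $\rho$ charges the invariant set of pairs $(p,\varphi_tp)$. On this set $t$ is an invariant function, so it is constant and we are done. We therefore assume that there is a uniform set $W$ of measure $w>0$ on which $y$ is never in the orbit of $x$, and we derive a contradiction.

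\smallskip
\emph{Step 1: choice of a tower and of a point.} Fix integers $k,M>20/w$. By absolute continuity, we can fix $\vep>0$ such that, for every $E\subset I$ of measure greater than $1-\vep$, the event ``$x\notin E$ or $y\notin E$'' has measure less than $w/10$. Take the towers of Definition~\ref{def:towers} for these $k$ and $\vep$, with $Q\to\infty$. Note that $|J|\le1/H\le 2/Q$. We claim that some $z=(x,y,s)\in W$ has the following properties.
\begin{enumerate}[(1)]
\item $x\in T^aJ$ and $y\in T^bJ$, for some $0\le a,b<H$.
\item For $i=1,2$, there is $1\le j_i\le k$ with $\hT^{j_in_i}z\in W$.
\item Let $W_a$ be the set of points of $W$ with first coordinate in $T^aJ$. For every $j\ge1$, the $j$-th forward and the $j$-th backward return times of $z$ to $W_a$ have absolute value in $[jH,MjH]$.
\end{enumerate}

Property (1) excludes measure less than $w/10$. The points of $W$ which fail (2) for a given $i$ form a set with $k+1$ disjoint iterates under $\hT^{n_i}$. So (2) excludes measure at most $2/k$. The lower bound in (3) follows from the disjointness of the floors. For the upper bound, the first return time has integral at most $1$ over $W_a$. By the maximal ergodic inequality for the induced map, the bound fails on a subset of $W_a$ of measure at most $1/(MH)$ in each direction. Summing over $a$, we exclude measure at most $2/M$. This proves the claim.

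Put $u=b-a$, $\tilde x=T^ux\in T^bJ$ and $\zeta=y-\tilde x$. Then $|u|\le Q$ and $0<|\zeta|\le2/Q$. For every $n$, the cocycle identity gives
\begin{equation}\label{eq:split}
f_n(y)-f_n(x)=[f_n(\tilde x+\zeta)-f_n(\tilde x)]+[f_u(T^nx)-f_u(x)].
\end{equation}

\smallskip
\emph{Step 2: both offsets are small.} Fix $i\in\{1,2\}$ and let $n=j_in_i$. By Definition~\ref{def:towers}(b), $T^nx=x+j_i\delta_i$ and $T^ny=y+j_i\delta_i$.

Each interval $T^{a'}J$ with $0\le a'<H+kn_i$ is contained in some $T^{a''}J_i$ with $0\le a''<\max(H,n_i)$. So the segment between $\tilde x$ and $y$ stays at distance $\theta/Q$ from the endpoints for $n$ steps. The segment between $x$ and $T^nx$ lies in $T^aJ_i$, so it stays at that distance during the $u$ steps from level $a$ to level $b$. Apply the mean value theorem and Corollary~\ref{cor:tower} to both brackets in \eqref{eq:split}. We obtain
\[
f_n(y)-f_n(x)=j_i\log Q\,\big[(C_f+o(1))\zeta n_i+(C_f+o(1))u\delta_i\big]+O\big((\log\log Q)^2\big).
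\]
This is $O(\log Q)$. By (2) and Lemma~\ref{lem:closing}, it is therefore $O(1)$. Hence, for $i=1,2$,
\[
\frac{n_i}{Q}\cdot\zeta Q+\delta_iQ\cdot\frac uQ=o\Big(|\zeta|Q+\frac{|u|}Q\Big)+O\Big(\frac{(\log\log Q)^2}{\log Q}\Big).
\]
The matrix of this linear system in $(\zeta Q,u/Q)$ has bounded entries, and its determinant is at least $1/2$ in absolute value. It follows that
\begin{equation}\label{eq:small}
|\zeta|Q+\frac{|u|}{Q}\ll\frac{(\log\log Q)^2}{\log Q}.
\end{equation}

\smallskip
\emph{Step 3: a long return.} Let $D=(\log Q)^{\gamma/2}$. Since $\zeta\neq0$, we can choose a dyadic $N$ with $|\zeta|N\log N\in[D/3,D]$. By \eqref{eq:small}, $N/Q\to\infty$. Choose a direction in which $y$ is $N$-regular. Let $n$ be the $j$-th return time of $z$ to $W_a$ in that direction, where $j=\lfloor N/(MH)\rfloor$. By (3), $N/(2M)\le|n|\le N$.

Lemma~\ref{lem:shear}, applied at $y$ with $\delta=-\zeta$, shows that $T^ny=T^n\tilde x+\zeta$ and
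\[
|f_n(y)-f_n(\tilde x)|=|C_f\zeta n|\log N+o(D)\asymp D .
\]
Both $x$ and $T^nx$ lie in $T^aJ$. So Corollary~\ref{cor:tower} and \eqref{eq:small} give
\[
|f_u(T^nx)-f_u(x)|\ll|J|\big(|u|\log Q+Q(\log\log Q)^2\big)\ll(\log\log Q)^2=o(D).
\]
By \eqref{eq:split}, $|f_n(y)-f_n(x)|\asymp D$. This is $O(\log Q)$, and it tends to infinity.

On the other hand, $|T^nx-x|\le2/Q$. Also $T^n\tilde x=T^uT^nx\in T^bJ$, so $|T^ny-y|=|T^n\tilde x-\tilde x|\le2/Q$. Since $\hT^nz\in W$, this contradicts Lemma~\ref{lem:closing}.
\end{proof}

\section{Proof of isomorphism rigidity}\label{sec:iso}

Let $\Psi$ be an isomorphism from $T^f$ to $S^g$, and apply Section~\ref{sec:section} to its graph. Then $\hrho$ is the graph of a map $x\mapsto(y(x),s(x))$, and $\Psi(x,t)=\psi_t(y(x),s(x))$. We identify a uniform set $W$ with its projection to $I$. Its measure will be taken close enough to $1$, depending only on $T$.

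\subsection{Matching of near returns}
We consider elements of $\Lambda(T)$ and $\Lambda(S)$ which depend on a parameter $N\to\infty$. An element of $\Lambda(T)$ is \emph{short} if it lies in $\Lambda_\ell(N^{o(1)})$ for some $\ell$ with $q_\ell=N^{1+o(1)}$. We use the same definition for $S$, with its own induction times. A pair $(D,D')\in\Lambda(T)\times\Lambda(S)$ is \emph{matched} if both entries are short and
\[
|\bar g\,\chi_S(D')-\bar f\,\chi_T(D)|\le N^{1-\kappa+o(1)}.
\]
By \eqref{eq:basic} and $\omega^{(\ell)}=A_{k,\ell}^\tr\omega^{(k)}$, a linear combination of boundedly many matched pairs, with integer coefficients of size $N^{o(1)}$, is matched. By (D5), a non-zero short $D'$ has $|\chi_S(D')|\ge N^{1-o(1)}$. Therefore
\begin{equation}\label{eq:unique}
(0,D')\text{ matched}\quad\Longrightarrow\quad D'=0\text{ for large }N.
\end{equation}

\begin{lemma}\label{lem:match}
For $i=1,2$, let $x_i$ and $x_i'=T^{n_i}x_i$ lie in $W$, with $|n_i|\le N^{1+o(1)}$. Suppose that $|x_1-x_2|+|x_1'-x_2'|\le N^{-1+o(1)}$. Then the pair
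\[
D=(x_1'-x_1)-(x_2'-x_2),\qquad D'=\big(y(x_1')-y(x_1)\big)-\big(y(x_2')-y(x_2)\big)
\]
is matched.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:typical}(d), there is $\ell$ with $q_\ell=N^{1+o(1)}$ such that $x_1,x_2$ lie in one floor of $\cP_\ell$, and $x_1',x_2'$ lie in one floor as well. Let $\xi_i,\xi_i'\in I^{(\ell)}$ be the points below $x_i,x_i'$ in their towers. The differences $x_i-\xi_i$ and $x_i'-\xi_i'$ depend only on the floors, so $D=(\xi_1'-\xi_1)-(\xi_2'-\xi_2)$. The point $\xi_i'$ is reached from $\xi_i$ in $O(1+|n_i|/q_\ell)$ forward or backward steps of the induced map. Hence $D$ is short.

We have $y(x_i')=S^{m_i}y(x_i)$ with $|m_i|\le N^{1+o(1)}$. By Proposition~\ref{prop:lip}(i), these points satisfy the same closeness assumption as the $x_i,x_i'$. So $D'$ is short too.

Finally, $g_{m_i}(y(x_i))=f_{n_i}(x_i)+O(1)$, since $s$ is bounded on $W$. By Lemma~\ref{lem:typical}(c) and \eqref{eq:time}, $|\bar gm_i-\bar fn_i|\le N^{1-\kappa+o(1)}$. Apply \eqref{eq:hom} to $\chi_T$ and $\chi_S$, which both have mean $1$.
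\end{proof}

Taking $x_2=x_2'=x_1$, we see that a single near return gives a matched pair.

\begin{prop}\label{prop:linear}
We have $c\Lambda(T)=\Lambda(S)$. The pair $(D,cD)$ is matched for every short $D$. Moreover, if $\xi'\colon\Lambda(S)\to\Z$ is a homomorphism and $\xi(D)=\xi'(cD)$, then
\begin{equation}\label{eq:freq}
\langle\xi\rangle_T/\bar f=\langle\xi'\rangle_S/\bar g.
\end{equation}
\end{prop}

\begin{proof}
Let $\ell\in\cL$ and $h=\min_\beta h_\beta^{(\ell-1)}$. For $0\le j<h$, the map $T^j$ is a translation on $I^{(\ell)}$. Hence
\[
T^{h_\alpha^{(\ell)}}x=x+\omega_\alpha^{(\ell)}\qquad\text{for }x\in E_{\ell,\alpha}:=\bigcup_{0\le j<h}T^jI_\alpha^{(\ell)}.
\]
Since $\ell\in\cL$, the measure of $E_{\ell,\alpha}$ is at least some $c_1>0$ which depends only on $T$. Take $W$ of measure greater than $1-c_1/3$. Then the points $x\in E_{\ell,\alpha}\cap W$ with $x+\omega_\alpha^{(\ell)}\in W$ have measure at least $c_1/3$.

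By Lemma~\ref{lem:typical}(a) and absolute continuity, for large $\ell$ we can choose such an $x$ so that $x$ and $y(x)$ are forward $N$-regular for all dyadic $N\in[q_\ell/\log^6q_\ell,\,q_\ell\log q_\ell]$. Indeed, there are only $O(\log\ell)$ such $N$. Put
\[
D_{\ell,\alpha}=y(x+\omega_\alpha^{(\ell)})-y(x)\in\Lambda(S),\qquad D_\ell=(D_{\ell,\alpha})_\alpha.
\]
By Lemma~\ref{lem:match}, $(\omega^{(\ell)}_\alpha,D_{\ell,\alpha})$ is matched for $N=q_\ell$. By Proposition~\ref{prop:lip}(i), $|D_\ell|\le q_\ell^{-1+o(1)}$.

Let $\ell<\ell'$ be consecutive elements of $\cL$. By (D1), $\ell'/\ell\to1$ and $q_{\ell'}=q_\ell^{1+o(1)}$, so $\|A_{\ell,\ell'}\|=q_\ell^{o(1)}$. Since $\omega^{(\ell')}=A_{\ell,\ell'}^\tr\omega^{(\ell)}$, each entry of $D_{\ell'}-A_{\ell,\ell'}^\tr D_\ell$ is matched with $0$. By \eqref{eq:unique}, these entries vanish for large $\ell$. As $B_\ell$ is invertible over $\Z$, there is a single vector $\vartheta\in\Lambda(S)^d$ with $D_\ell=B_\ell^\tr\vartheta$ for all large $\ell\in\cL$. By (D6), $\vartheta=c'\omega$ for some real $c'$. Thus $D_\ell=c'\omega^{(\ell)}$.

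If $\alpha$ labels the leftmost interval of level $\ell$, then $\omega_\alpha^{(\ell)}\asymp1/q_\ell$. Proposition~\ref{prop:lip}(ii) applies to this return and gives $c'=c$. Hence $c\Lambda(T)\subset\Lambda(S)$. The same argument for $\Psi^{-1}$ gives the opposite inclusion.

A short $D$ is a combination, with integer coefficients of size $N^{o(1)}$, of the $\omega_\alpha^{(\ell)}$ for some $\ell\in\cL$ with $q_\ell=N^{1+o(1)}$. So $(D,cD)$ is matched.

Finally, $\xi(\omega_\alpha^{(\ell)})=\xi'(D_{\ell,\alpha})$. These two displacements are made in $n=h_\alpha^{(\ell)}$ steps of $T$ and in $m\sim n\bar f/\bar g$ steps of $S$, respectively. Divide by $n$ and use \eqref{eq:hom} to get \eqref{eq:freq}.
\end{proof}

\subsection{Invariants and the transverse form of an isomorphism}
We need two algebraic facts.

\begin{lemma}\label{lem:alg}
Let $T\in\DC$.
\begin{enumerate}[(i)]
\item The numbers $\langle\xi\rangle_T$, for $\xi\in\mathrm{Hom}(\Lambda(T),\Z)$, form the group $\Lambda(T)$.
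\item If $u\in\R$ and $u\Lambda(T)=\Lambda(T)$, then $u=\pm1$.
\end{enumerate}
\end{lemma}

\begin{proof}
By rational independence, $v\mapsto\langle v,\omega\rangle$ identifies $\Z^d/(\Z^d\cap\ker\Omega)$ with $\Lambda(T)$. By unimodularity, the homomorphisms to $\Z$ are exactly those given by $\xi(\omega_\alpha)=(\Omega v)_\alpha$ with $v\in\Z^d$. For these, $\langle\xi\rangle_T=\langle\Omega v,\lambda\rangle=-\langle v,\omega\rangle$. This proves (i).

In (ii), both $u$ and $u^{-1}$ preserve a non-zero finitely generated subgroup of $\R$, so they are algebraic integers. They lie in the field generated by the lengths, which is purely transcendental over $\Q$ by (D4). Hence they are rational, and $u=\pm1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:iso}]
By \eqref{eq:freq} and Lemma~\ref{lem:alg}(i), $\Lambda(T)/\bar f=\Lambda(S)/\bar g$. Since $\Lambda(S)=c\Lambda(T)$, the number $c\bar f/\bar g=C_f/C_g$ maps $\Lambda(T)$ onto itself. By Lemma~\ref{lem:alg}(ii), $|C_f|=|C_g|$.

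Put $b(x)=y(x)-cx$. For almost every point of $W$, the relative measure of $W$ in its floor of $\cP_\ell$ tends to $1$, by martingale convergence. Fix two such points $x,x'$. For $\ell\in\cL$, let $F,F'\in\cP_{\ell-1}$ be the floors containing them. By positivity, any given tower of level $\ell$ has a floor inside $F$ and a floor inside $F'$. These occupy proportions of $F$ and $F'$ which are bounded below, and a power of $T$ translates one onto the other. So for large $\ell\in\cL$ there are points
\[
x_\ell\in F\cap W,\qquad x_\ell'=T^{n}x_\ell\in F'\cap W,\qquad |n|<q_\ell .
\]
The numbers $\beta_\ell=b(x_\ell')-b(x_\ell)$ belong to $\Lambda(S)$. By continuity on $W$, they converge to $b(x')-b(x)$.

Let $\ell<\ell'$ be consecutive in $\cL$. Then $x_\ell,x_{\ell'}\in F$ and $x_\ell',x'_{\ell'}\in F'$. So Lemma~\ref{lem:match} applies with $N=q_\ell$, and gives a matched pair $(D,D')$ with $D'-cD=\beta_\ell-\beta_{\ell'}$. The pair $(D,cD)$ is matched too. By \eqref{eq:unique}, $\beta_\ell=\beta_{\ell'}$ for large $\ell$. Therefore $b(x')-b(x)\in\Lambda(S)$.

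Thus $b(x)$ is almost everywhere constant on $W$ modulo $\Lambda(S)$. Since $b(Tx)-b(x)\in\Lambda(S)$, ergodicity extends this to almost all of $I$. Flowing changes $y$ only by elements of $\Lambda(S)$, so the same relation holds for $\Psi(x,t)$.

As $\Lambda(S)$ is countable, $y(x)$ coincides with an affine map $a(x)$ of slope $c$ on a set $E$ of positive measure. The isomorphism sends the section $E\times\{0\}$ to the section $\{(a(x),s(x)):x\in E\}$. Comparing first returns to these sections gives
\[
S_{a(E)}\circ a=a\circ T_E,\qquad f_E-g_{a(E)}\circ a=s\circ T_E-s .
\]
Conversely, these two identities give an isomorphism, since inducing on the base and changing the roof by a coboundary both preserve the isomorphism class of a special flow.
\end{proof}

\subsection{Conclusions}\label{sec:conclusions}
We now deduce the other statements of the introduction. The passage from self-joinings to joinings of two flows is in the spirit of del Junco and Rudolph \cite{dJR}. The passage to higher orders follows an argument of Ryzhikov for flows (see \cite{Ry,RT}), which we include for completeness.

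\begin{proof}[Proof of Theorem~\ref{thm:joinings}]
\emph{Two flows.} Let $\rho$ be an ergodic joining of $\varphi=T^f$ and $\psi=S^g$ other than the product. By Theorem~\ref{thm:FEJ}, it has finite fibers over both factors. Take its relatively independent square over $X_f$ and project it to $X_g\times X_g$. This is a self-joining of $\psi$ with finite fibers, so it is singular to the product measure. By Proposition~\ref{prop:MSJ} and ergodic decomposition, it is carried by pairs of points on the same orbit.

Hence almost every fiber of $\rho$ over $X_f$ lies on a single orbit of $\psi$. The earliest points of the fibers form an invariant set of positive measure. By ergodicity, the fibers are single points. By symmetry, $\rho$ is the graph of an isomorphism. Proposition~\ref{prop:MSJ} also shows that two isomorphisms differ by a time shift.

\emph{Several flows.} In an ergodic joining, any two coordinates are now either independent or related by an isomorphism. Keep one coordinate from each class of related coordinates. It remains to show that a pairwise independent ergodic joining is the product.

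Let $\rho$ be a counterexample with the least number $n\ge3$ of flows $(X_i,\varphi^i)$. Then all its proper marginals are products. Let $Y=X_1\times\dots\times X_{n-1}$. There is a real function $F\in L^2(X_n)$ of mean zero whose conditional expectation $G$ with respect to $Y$ is not zero. Let $\rho_t$ be the image of $\rho$ under $\varphi^1_t$, acting on the first coordinate only. It is an ergodic joining with the same marginal on $Y$.

Join $\rho$ and $\rho_t$ relatively independently over $Y$, and consider the induced self-joining of $\varphi^n$. It gives $F\otimes F$ the integral $\langle G,G\circ(\varphi^1_{-t}\times\mathrm{Id})\rangle$. This is non-zero for small $t\neq0$, so the self-joining is not the product. Almost every ergodic component of the relatively independent joining has marginals $\rho$ and $\rho_t$. By Proposition~\ref{prop:MSJ}, on some such component the two $X_n$-coordinates differ by a constant time shift $\varphi^n_s$. Therefore $\rho$ is invariant under
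\[
\varphi^1_t\times\mathrm{Id}\times\dots\times\mathrm{Id}\times\varphi^n_{-s}.
\]
If $s\neq0$, this map is ergodic on the factor $X_1\times X_n$, by mixing, and fixes the other coordinates. If $s=0$, it is ergodic on $X_1$ and fixes the other coordinates. An ergodic factor is independent of the invariant sets. So in both cases $\rho$ is the product of two proper marginals, which is a contradiction.

\emph{Rescalings.} Suppose that the rescalings of $T^f$ by $p$ and $p'$ are not disjoint. They are special flows over $T$ or $T^{-1}$, both of which lie in $\DC$, so they are isomorphic. Their asymmetries are $C_f/|p|$ and $C_f/|p'|$. By Theorem~\ref{thm:iso}, $|p|=|p'|$.

It remains to exclude that a flow $T^f$ is isomorphic to its inverse. In that case $S=T^{-1}$, $g=f\circ T^{-1}$, $\bar g=\bar f$ and $c=1$. Since $\langle\xi\rangle_{T^{-1}}=-\langle\xi\rangle_T$, equation \eqref{eq:freq} gives $\langle\xi\rangle_T=0$ for all $\xi$. This contradicts Lemma~\ref{lem:alg}(i).
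\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Section~\ref{sec:reduction} and Proposition~\ref{prop:full}, every minimal component of a typical flow in $\mathscr U'_{\neg min}$ is isomorphic to some $T^f$ with $T\in\DC$ and $f\in\Asym(T)$. Its frequency module is $\Lambda(T)/\bar f$. Apply Theorems~\ref{thm:joinings} and~\ref{thm:iso}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:rot}]
The first assertion is clear. Suppose that the flows are not disjoint, so that they are isomorphic. If $\alpha$ is the rotation number, then $\Lambda(T)=\Lambda(S)=\Z+\alpha\Z$. By Proposition~\ref{prop:linear} and Lemma~\ref{lem:alg}(ii), $c=\pm1$. Since $|C_f|=|C_g|$, it follows that $\bar f=\bar g$. Now \eqref{eq:freq} forces $c=1$.

By Theorem~\ref{thm:iso}, $y(x)$ lies on the orbit of $x+b$ under the rotation. Hence $(y(x),s(x))=\psi_{u(x)}(x+b,0)$ for a measurable function $u$. Equivariance gives $f(x)-g(x+b)=u(Tx)-u(x)$.
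\end{proof}

\end{document}
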